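\documentclass[a4paper,10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{test}{Test}

\newcommand{\e}{\varepsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bG}{\mathbb{G}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Poly}{Poly}
\DeclareMathOperator{\rej}{rej}
\DeclareMathOperator{\Var}{Var}

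\title{Every Hereditary Property of Functions\\ on a Product Space is Testable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix finite sets $\Sigma$ and $R$. A property of functions $f:\Sigma^n\to R$ is hereditary if it is preserved by restriction to subcubes. For Boolean functions, this means fixing, negating and identifying variables. We prove that every hereditary property is testable with one-sided error and a number of queries independent of $n$, and that the distance to it can be estimated with a number of queries independent of $n$.

This is an analogue for product spaces of the Alon--Shapira theorem on graphs. It covers direct sums, tensors of bounded rank, juntas, polynomial threshold functions, all hereditary affine-invariant properties over $\F$, and all bounded combinations of these. The proof rests on an inverse theorem, of every order, for box norms over random partitions of the coordinates. It gives no explicit bound on the number of queries.
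\end{abstract}

\section{Introduction}

We begin with the setting. Let $\Sigma$ be an alphabet of size $q\ge2$, let $R$ be a finite set, and write $[n]=\{1,\dots,n\}$. A \emph{property} $\cP$ consists of a nonempty set $\cP_n$ of functions $\Sigma^n\to R$ for each $n\geq 1$. We write $\dist(f,\cP)$ for the least fraction of values of $f$ that must be changed to obtain a member of $\cP_n$.

A map between two product sets is a \emph{projection} if each output coordinate depends on at most one input coordinate. An injective projection is an \emph{embedding}, and its image is a \emph{subcube}. When $\Sigma=\{0,1\}$, a projection replaces each variable $x_i$ by $0$, $1$, $y_l$ or $\neg y_l$. The property $\cP$ is \emph{hereditary} if $f\circ C\in\cP_m$ for every $f\in\cP_n$ and every embedding $C:\Sigma^m\to\Sigma^n$.

Direct sums $f_1(x_1)\oplus\dots\oplus f_n(x_n)$, or equivalently sign tensors of rank one, form a hereditary property. Dinur and Golubev \cite{DG19}, building on \cite{BLR93,DDGKS17}, showed that they can be tested by looking inside a small random subcube. Later work treated other groups \cite{BP21}, other tests \cite{WYZ24}, and sums of functions of $k$ variables \cite{BSS20,ASS23}. In each case heredity gives completeness, while soundness is derived from the algebra of the particular property. We show that heredity alone implies soundness. The test is the natural one, used for polynomials in \cite{BSS20,ASS23}.

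\medskip\hrule
\begin{test}[Subcube test with parameter $M$]\label{test}
The input is query access to $f:\Sigma^n\to R$.
\begin{enumerate}[nosep]
\item For each $i\in[n]$, independently and uniformly choose $\pi(i)\in[M]$ and a permutation $\sigma_i$ of $\Sigma$. Define $D:\Sigma^M\to\Sigma^n$ by $D(y)_i=\sigma_i(y_{\pi(i)})$.
\item Query $f$ at the $q^M$ points $D(y)$.
\item Reject iff $\pi$ is onto and $f\circ D\notin\cP_M$.
\end{enumerate}
\end{test}
\hrule\medskip

Put $d_M(f)=\E_D\dist(f\circ D,\cP)$.

\begin{theorem}[Main]\label{thm:main}
For every hereditary property $\cP$ and every $\e>0$ there are $M$ and $n_0$ such that, for all $n\ge n_0$ and all $f:\Sigma^n\to R$,
\[ |\dist(f,\cP)-d_M(f)|\le\e. \]
\end{theorem}

Test~\ref{test} never rejects a member of $\cP$, and it rejects $f$ with probability at least $d_M(f)-o_n(1)$. Repeating it, and reading all of $f$ when $n$ is small, gives the following.

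\begin{corollary}
Every hereditary property has a non-adaptive $\e$-tester with one-sided error whose number of queries is independent of $n$. The distance to the property can also be estimated within $\pm\e$, with probability $2/3$, using a number of queries independent of $n$.
\end{corollary}

\paragraph{Examples.}
Hereditary properties include tensors of rank at most $r$ over a finite field, $k$-juntas, decision trees and DNFs of size $s$, halfspaces, and polynomial threshold functions of degree $k$. Embeddings of Boolean cubes are affine maps, so every affine-invariant property over $\F$ that passes to affine subspaces is hereditary. Moreover, if $\cP^1,\dots,\cP^r$ are hereditary and $T:R^r\to R$ is fixed, then so is $\{T(f_1,\dots,f_r):f_i\in\cP^i\}$. For instance, the theorem applies to the XOR of an intersection of $r$ halfspaces with a cubic polynomial over $\F$. This class is neither affine-invariant nor noise stable.

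Neither negation nor identification can be dropped from the hypothesis. Monotonicity is closed under all the operations except negation, unateness is closed under all except identification, and both require $n^{\Omega(1)}$ queries \cite{CWX17}.

\paragraph{Earlier work.}
The question of which symmetries make a property testable is surveyed by Sudan \cite{Sud10}. Hereditary properties of dense graphs and hypergraphs are testable \cite{AS08,RS09,AT10}, and for graphs their distance can be estimated \cite{FN07}. For affine-invariant properties the corresponding theorems are due to Bhattacharyya, Fischer, Hatami, Hatami and Lovett \cite{BFHHL13}, Tidor and Zhao \cite{TZ22}, and Hatami and Lovett \cite{HL13}. Theorem~\ref{thm:main} contains the case of hereditary affine-invariant properties over $\F$, and it assumes no symmetry that mixes coordinates.

Without such a symmetry, testers have been found for particular kinds of classes. Examples are juntas \cite{FKRSS04}, classes well approximated by juntas \cite{DLM07}, and halfspaces \cite{MORS10}. Dachman-Soled and Servedio \cite{DS11} studied classes closed under identification and negation of variables, and showed that suitable testers for them can be put in a canonical form. We know of no earlier theorem asserting that a tester always exists. The results on particular classes come with explicit bounds, and the constants in \cite{DG19} do not depend on the alphabet. Our argument gives neither of these features.

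\paragraph{The method.}
Following the compactness approach of \cite{LS10,ES12}, we pass from a sequence of counterexamples $f_j$ to an ultraproduct $f$. We then find approximate copies of $f_j$ among a positive-measure set of subcubes of $f$. This requires knowing the joint law of the values of $f$ on a subcube. We show that it is governed by a tower of abelian extensions over a base generated by Gaussian polynomials and single coordinates.

Such towers go back to Host and Kra \cite{HK05}. Our decomposition into rank-one modules follows the point of view of Szegedy \cite{Sze12}; see also \cite{CS23}. Those theories use translations or exact idempotence of the cube measures, and we have neither, so we prove what we need directly. Higher-order inverse theorems on product spaces were anticipated in \cite{BKM23}, and the first level of our tower is closely related to the swap norm of \cite{BKLM24}. We join characters defined on small sets of coordinates by an interpolation formula in the spirit of the Shapka test of \cite{DG19}.

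\paragraph{Structure of the Paper.}
Section~\ref{sec:test} states the structure theorem and deduces Theorem~\ref{thm:main} from it. Section~\ref{sec:factors} develops the factors in the tower, Section~\ref{sec:poly} tests polynomials with values in a compact group, and Section~\ref{sec:char} studies characters. The two halves of the structure theorem are proved in Sections~\ref{sec:real} and~\ref{sec:inverse}. Section~\ref{sec:further} lists open questions.

\section{The Subcube Test}\label{sec:test}

We assume $q\ge3$ everywhere except in the first step of Subsection~\ref{sub:main}, which reduces $q=2$ to $q=4$.

\subsection{Ultraproducts and standard tools}

Let $\cU$ be a nonprincipal ultrafilter on a countable set, and let $n_j\to\infty$ along $\cU$. ``Most $j$'' means a set in $\cU$. Let $N$ be the ultraproduct of the sets $[n_j]$. For a finite probability space $\Gamma$, the ultraproduct of the spaces $\Gamma^{n_j}$, with its Loeb measure, is denoted $\Gamma^N$. Put $\Omega=\Sigma^N$. Ultraproducts of sets and functions are called \emph{internal}.

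We use countable saturation, Keisler's Fubini theorem, and approximation of measurable sets from inside and outside by internal sets. We also use that a measurable map $\Theta$ into a compact metric space is almost everywhere the limit of a sequence $(\Theta_j)$, called a \emph{lifting}. See \cite{Kei84,ES12}. For an internal $K\subseteq N$ and $z\in\Gamma^{N\setminus K}$, the \emph{slice} $F_z$ is the function $F(\cdot,z)$ on $\Gamma^K$. We write $F\perp\cY$ for $\E[F|\cY]=0$, and $F\in\cY$ to say that $F$ is $\cY$-measurable.

A pair $(x,x')$ is \emph{$\rho$-correlated} if $x'$ is obtained from $x$ by resampling each coordinate with probability $1-\rho$. The following results are independent of the dimension, so they also hold in ultraproducts.

\begin{enumerate}[label=(T\arabic*)]
\item If $(a_i,b_i)$ are independent pairs, each of maximal correlation at most $\rho$, then $\Var\E[F(a)|b]\le\rho^2\Var F$ \cite{Wit75}. If $b_i$ is a randomized function of $a_i$ that is then erased with probability $1-t$, one can take $\rho^2=t$.
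\item For fixed $\Gamma$ and $d$, functions of Efron--Stein degree at most $d$ satisfy $\|F\|_4=O(\|F\|_2)$. For $0\le\rho\le\rho_0<1$, a $\rho$-correlated pair lies in $E\times E$ with probability at most $\Pr[E]^{1+\kappa}$, where $\kappa=\kappa(\Gamma,\rho_0)>0$ \cite{OD14}.
\item In any product of finite probability spaces, a $\rho$-correlated pair with $\rho<1$ lies in $E\times E'$ with probability at least $\min(\Pr[E],\Pr[E'])^{O_\rho(1)}$ \cite{MOS13}. So in an ultraproduct the noise operator maps $\one_E$ to an almost everywhere positive function whenever $\Pr[E]>0$. Consequently $E\times E$ has positive measure under every product self-coupling that gives, in each coordinate, weight at least $\alpha>0$ to the independent coupling. Indeed, such a coupling is a Markov step followed by noise.
\item For bias bounded away from $0$ and $1$, a Boolean function of bounded total influence is $\e$-close to a junta whose size is independent of the dimension \cite{Fri98,OD14}.
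\item Represent a real function of pure Efron--Stein degree $d$ on $\Gamma^n$ by its symmetric coefficient tensor in an orthonormal product basis. A \emph{flattening} is a matrix obtained by splitting the $d$ indices into two nonempty groups. Consider finitely many such functions of bounded degree and variance. Suppose all flattenings have operator norm $o(1)$ and, when $d=1$, all coefficients are $o(1)$. Then all influences are $o(1)$ and the functions are asymptotically jointly Gaussian. This is the invariance principle \cite{MOO10} combined with the fourth moment theorem \cite{NP05,PT05}.
\end{enumerate}

\subsection{Random cubes}

A \emph{cube} is a projection from $\{0,1\}^m$ or $\Sigma^m$ into $\Sigma^n$ or $\Omega$. Each of its coordinates is a function of at most one variable, called the \emph{type} of the coordinate. The coordinate is \emph{active} in variable $l$ if its type is a nonconstant function of that variable. Fix an integer $L\ge2$ and put $p=(q-1)/(qL)$. We use three distributions.

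\begin{itemize}
\item A \emph{$\mu$-cube} $c$ has domain $\{0,1\}^L$. Each coordinate independently chooses a variable and a uniform map $\{0,1\}\to\Sigma$. It is active in each variable with probability $p$.
\item An \emph{exact cube} $c:\{0,1\}^L\to\Sigma^n$ is uniform subject to having exactly $a=\lfloor pn\rfloor+1$ coordinates active in each variable. Here $n$ is large.
\item A \emph{$\nu_n$-cube} is a map $C:\Sigma^n\to\Omega$. Each coordinate independently chooses a uniform variable and applies to it a uniform map $\Sigma\to\Sigma$ with probability $\alpha=q(1-pn/a)$, and a uniform permutation otherwise.
\end{itemize}
For large $n$, the number $\alpha$ is rational and lies in $(0,1)$. Since $(a/n)(1-\alpha/q)=p$, \emph{the composition $C\circ c$ is a $\mu$-cube for every fixed exact cube $c$}.

For $m\le L$ and $g$ with values in an abelian group, put
\[ \partial^m g(c)=\sum_{\omega\in\{0,1\}^m}(-1)^{|\omega|}g(c(\omega,0)). \]
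For complex-valued $g$, the same symbol denotes the product over $\omega$, with the factors of odd $|\omega|$ conjugated.

\subsection{The structure theorem}

Let $k\ge1$ and $0<\delta\le1/k$. Draw $x\in\Omega$ and, independently, give each coordinate each of the marks $1,\dots,k$ with probability $\delta$, and no mark otherwise. Let $\cC_\delta$ be the $\sigma$-algebra generated by the measurable functions of $x$ and the marks that, for some $l$, ignore the symbols at the coordinates marked $l$. The functions $F\in L^2(\Omega)$ with
\[ \lim_{\delta\to0}\|F-\E[F|\cC_\delta]\|_2=0 \]
form a closed subspace that is stable under Lipschitz operations. So they are the $L^2$ space of a $\sigma$-algebra, which we call $Z_{k-1}$. These $\sigma$-algebras increase with $k$. Let $Z_\infty$ be their join.

For a random cube $C$ and a $\sigma$-algebra $\cY$ on $\Omega$, let $V_\cY(C)$ be generated by the functions $F(C(y))$, for all $y$ and all $F\in\cY$. We abbreviate $V_{Z_k}$ to $V_k$. The next lemma is proved in Section~\ref{sec:factors}.

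\begin{lemma}\label{lem:vertex}
Let $C$ be a $\nu_n$-cube and let $F,F_y$ be bounded functions on $\Omega$.
\begin{enumerate}[label=(\alph*),nosep]
\item $\E[F(C(y))|V_s(C)]=\E[F|Z_s](C(y))$ for every $y$ and $s$.
\item $\E[\prod_yF_y(C(y))\,|\,V_\infty(C)]=\prod_y\E[F_y|Z_\infty](C(y))$.
\end{enumerate}
\end{lemma}

\begin{definition}
For $1\le k<L$, a \emph{character of degree $k$} is a measurable $\chi:\Omega\to\mathbb C$ with $|\chi|=1$ such that $\partial^{k+1}\chi(c)$ is $V_{k-1}(c)$-measurable for a $\mu$-cube $c$.
\end{definition}

\begin{definition}\label{def:real}
A $\sigma$-algebra $\cY$ on $\Omega$ is \emph{realizable} if the following holds. Let $\Theta$ be a $\cY$-measurable map into a compact metric space $(X,d)$, with lifting $(\Theta_j)$. Fix $\e>0$ and finitely many bounded Borel functions $F$ on $X^{\{0,1\}^L}$. Then for most $j$ there is a $V_\cY(C)$-measurable probability density $w_j$ with respect to $\nu_{n_j}$ with the properties below. In them, $C\sim w_j\nu_{n_j}$, the point $y\in\Sigma^{n_j}$ is uniform, and $c$ is an independent exact cube in $\Sigma^{n_j}$.
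\begin{enumerate}[label=(R\arabic*),nosep]
\item $\E\, d(\Theta(C(y)),\Theta_j(y))<\e$.
\item For each given $F$, the mean of $F(\Theta\circ C\circ c)$ is within $\e$ of its mean when $C\circ c$ is replaced by a $\mu$-cube.
\item The laws of $\Theta\circ C\circ c$ are absolutely continuous, uniformly in $j$, with respect to the law of $\Theta$ on a $\mu$-cube.
\end{enumerate}
\end{definition}

Condition (R1) says that the finite map $\Theta_j$ occurs approximately, with positive probability, as a restriction of its own limit. Conditions (R2) and (R3) serve the induction.

\begin{theorem}[Structure theorem]\label{thm:structure}
In every ultraproduct $\Omega$, and for every $0\le k<L$:
\begin{enumerate}[label=(\alph*),nosep]
\item if $k\ge1$, then $Z_k$ is generated by $Z_{k-1}$ and the characters of degree $k$;
\item $Z_k$ is realizable.
\end{enumerate}
\end{theorem}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:main}

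Each point $D(y)$ is uniform, and $D$ is an embedding with probability $1-o_n(1)$. Hence $d_M(f)\le\dist(f,\cP)+o_n(1)$, and only the reverse inequality needs proof. Also $d_M\le d_{M'}$ when $M$ divides $M'$. To see this, compose the $M'$-dimensional subcube with an embedding that uses each of $M$ variables equally often, through uniform permutations.

\paragraph{The Boolean alphabet.}
Assume the theorem for $q=4$, and let $\cP$ be a hereditary property on $\{0,1\}$. Let $\cP'$ consist of the functions on $[4]^n$ whose compositions with all embeddings $\{0,1\}^m\to[4]^n$ lie in $\cP$. This property is hereditary. Fix a balanced map $\kappa:[4]\to\{0,1\}$ and apply it coordinatewise. A random coordinatewise section of $\kappa$ shows that $\dist(f,\cP)\le\dist(f\circ\kappa,\cP')$.

Up to negation there are three balanced maps. Let $\iota:[4]^M\to\{0,1\}^{3M}$ apply all three to each variable and then add a uniform shift. A random $M$-dimensional restriction of $f\circ\kappa$ has the law of $G\circ\iota$, where $G$ is an independent random $3M$-dimensional restriction of $f$. Each $\iota(y)$ is uniform, and $g\circ\iota\in\cP'$ for $g\in\cP$. So $\cP'_M$ is nonempty, and the quantity $d_M(f\circ\kappa)$ for $\cP'$ is at most $d_{3M}(f)$. This proves the case $q=2$.

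\paragraph{Repairing the limit.}
Now let $q\ge3$, and suppose the theorem fails. Then there are $\e>0$ and functions $f_j:\Sigma^{n_j}\to R$, with $n_j\to\infty$, such that $\dist(f_j,\cP)>d_{j!}(f_j)+\e$. Let $f:\Omega\to R$ be their limit.

Let $D:\Sigma^M\to\Omega$ be chosen as in Test~\ref{test}, let $g_D\in\cP_M$ be nearest to $f\circ D$, and let $u\in\Sigma^M$ be uniform. Put
\[ e_M(x)=\Pr[g_D(u)\ne f(D(u))\mid D(u)=x]. \]
Let $e$ be the weak limit of $e_M$ as $M=m!$ tends to infinity along an ultrafilter. Since $\E e_M=\lim_\cU d_M(f_j)$,
\begin{equation}\label{eq:gap}
\E e\le\lim_\cU\dist(f_j,\cP)-\e.
\end{equation}

\emph{Claim. For every $L$, every large $n$ and $\nu_n$-almost every $C$, there is a distribution on $g\in\cP_n$ with $\Pr[g(y)\ne f(C(y))]=e(C(y))$ for all $y$.}

For large $M=m!$, take a list of $M$ types whose frequencies are exactly those prescribed by $\nu_n$. Order the list at random and compose each type with an independent uniform permutation. This gives an embedding $B:\Sigma^n\to\Sigma^M$. Then $C=D\circ B$ is a $\nu_n$-cube and $g=g_D\circ B$ lies in $\cP_n$.

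Fix $y$ and put $u=B(y)$. Let $w(C)$ be a bounded real function with $\E[w|C(y)]=0$. If $B'$ is a copy of $B$ that is conditionally independent given $u$, then
\[ \|\E[w(C)|D,u]\|_2^2=\E[w(D\circ B)\,w(D\circ B')]. \]
For fixed $B,B'$, the pair $(D\circ B,D\circ B')$ has independent, identically distributed coordinates. As $M\to\infty$, the law of one coordinate converges in probability to that of two types that are conditionally independent given their common value at $y$. By (T1), applied conditionally on $C(y)$, the displayed quantity tends to zero.

The event $g(y)\neq f(C(y))$ is determined by $(D,u)$. So its conditional probability given $C$ converges weakly to $e(C(y))$. Taking weak limits of the finitely many functions $\Pr[g=g_0|C]$, for $g_0\in\cP_n$, proves the claim.

\paragraph{Returning to $f_j$.}
For $r\in R$ put $h_r=\E[\one_{f=r}|Z_\infty]$. Put $u_r=\E[e\one_{f=r}|Z_\infty]/h_r$ where $h_r>0$, and $u_r=1$ elsewhere. Then $\E\,u_{f(x)}(x)=\E e$. By the claim, for $\nu_{n_j}$-almost every $C$,
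\[ \dist(f_j,\cP)\le\E_y\big[\one_{f(C(y))\ne f_j(y)}+\one_{f(C(y))=f_j(y)}\,e(C(y))\big]. \]
Condition on $V_\infty(C)$. Condition further on the event that $f(C(y))=f_j(y)$ for every $y$ with $h_{f_j(y)}(C(y))>0$. By Lemma~\ref{lem:vertex}(b), this event has positive conditional probability, and we obtain
\begin{equation}\label{eq:cost}
\dist(f_j,\cP)\le\E_y\,u_{f_j(y)}(C(y))\qquad\text{for almost every }C.
\end{equation}

The functions $u_r$ do not depend on $L$. Put $\tilde u_r=\E[u_r|Z_s]$ and $v=\sum_r\E[\,|u_r-\tilde u_r|\mid Z_s]$, choosing $s\ge1$ so large that $\E v<\e/4$. Take $L=s+1$ and apply Theorem~\ref{thm:structure}(b) to $\Theta=((\tilde u_r)_r,v)$. Integrate \eqref{eq:cost} against $w_j$. By Lemma~\ref{lem:vertex}(a), the right side is at most the mean of $(\tilde u_{f_j(y)}+v)(C(y))$. By (R1) with a small enough error parameter, for most $j$ this is at most
\[ \E[\tilde u_{f(x)}(x)+v(x)]+\e/4\le\E e+3\e/4. \]
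This contradicts \eqref{eq:gap}. \qed

\section{Cylinder Factors}\label{sec:factors}

Let $(\theta,u_1,\dots,u_k)$ be an internal random tuple in which the \emph{blocks} $u_l$ are conditionally independent given $\theta$. Its \emph{cylinder algebra} $\cC$ is generated by the measurable functions that ignore some block. For bounded $F$, take two conditionally independent samples of each block. The box norm is defined by letting $\|F\|_\square^{2^k}$ be the mean of the product of the $2^k$ resulting values of $F$, with alternating conjugation.

We have $F\perp\cC$ if and only if $\|F\|_\square=0$. One direction is the Gowers--Cauchy--Schwarz inequality. For the other, freeze the second samples and observe that all factors but one lie in $\cC$. Thus $F$ is uniquely the sum of a $\cC$-measurable function and a function of box norm zero. This gives the first two facts below, and the third is immediate.
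\begin{enumerate}[label=(B\arabic*),nosep]
\item Adding to $\theta$ a parameter that is conditionally independent of the blocks does not change $\E[F|\cC]$ when $F$ does not involve the parameter. Dually, averaging over the parameter preserves cylinder measurability.
\item $\E[\,\cdot\,|\cC]$ commutes with freezing a function of $\theta$ at almost every value.
\item Moving some coordinates of a block into $\theta$ enlarges $\cC$.
\end{enumerate}

Let $\Gamma$ be a finite probability space. A \emph{line} is a set of $q$ points of $\Gamma$ of equal positive mass, and a \emph{direction} is a family of disjoint lines. Let $\cD=(D_1,\dots,D_k)$ be a tuple of directions. Draw $\gamma\in\Gamma^N$ and independent marks as before. For the coordinates marked $l$ at which $\gamma_i$ lies on a line of $D_l$, let $u_l$ record the position of $\gamma_i$ on that line. Let $\theta$ record everything else. This defines a cylinder algebra $\cC_\delta$, and the limit $\delta\to0$ defines a $\sigma$-algebra $Z(\cD)$ on $\Gamma^N$. The factor $Z_{k-1}$ is the case in which $\Gamma=\Sigma$ and each $D_l$ is the single line $\Sigma$.

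\begin{lemma}\label{lem:calc}
\begin{enumerate}[label=(\alph*)]
\item If $F\perp Z(\cD)$, then $\E[F|\cC_\delta]=0$ for all $\delta$. Hence $\E[F|\cC_\delta]\to\E[F|Z(\cD)]$ for all $F\in L^2$, and a bounded $F$ is orthogonal to $Z(\cD)$ iff its box norms vanish for all $\delta$.
\item Let $\psi:\Gamma'\to\Gamma$ preserve measure, and apply it coordinatewise. Suppose that, for every $l$, it maps each line of $D'_l$ to a point or onto a line of $D_l$. Then $F\in Z(\cD)$ implies $F\circ\psi\in Z(\cD')$. If for some $l$ all lines of $D_l'$ map to points, then $F\circ\psi\in Z(\cD')$ for every $F$. If instead every line of every $D_l$ is the image of a line of $D'_l$, then both $F\mapsto F\circ\psi$ and its adjoint $G\mapsto\E[G|\psi]$ intertwine the projections onto $Z(\cD)$ and $Z(\cD')$.
\item For two tuples $\cD,\cD'$ on the same $\Gamma$, the projections onto $Z(\cD)$ and $Z(\cD')$ commute.
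\item If $F\in Z(\cD)$ and $K$ is internal, then almost every slice $F_z$ lies in the factor $Z(\cD)$ of $\Gamma^K$.
\item Partition $N$ into $m\ge k$ internal parts, where $m$ is finite. If $F$ is bounded and, on each union of $k$ parts, almost all slices of $F$ lie in $Z_{k-1}$, then $F\in Z_{k-1}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Put $G_0=\E[F|\cC_\delta]$ and $G=\E[G_0|\gamma]$. Keep each mark with probability $\delta'/\delta$. By (B3) and (B1), the conditional expectation of $G_0$ given $\gamma$ and the surviving marks lies in $\cC_{\delta'}$. By (T1), it is within $\sqrt{\delta'/\delta}\,\|F\|_2$ of $G$. So $G\in Z(\cD)$, and $\|G_0\|_2^2=\langle F,G\rangle=0$.

(b) Using the same marks on both spaces, a function that ignores block $l$ pulls back to one that ignores block $l$. This gives the first assertion, and the second is clear. For the third, let $F\perp Z(\cD)$ be bounded. A box norm of $F\circ\psi$ equals a box norm of $F$ in which the probability of mark $l$ is a positive number depending on the line of $D_l$. Thin these marks to a common rate. Then (a), (B1) and (B3) show that this box norm vanishes. So pullback preserves orthogonality as well as measurability.

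(c) It suffices to show that a bounded $F\in Z(\cD')$ which is orthogonal to $Z(\cD)\cap Z(\cD')$ is orthogonal to $Z(\cD)$. Fix $\delta<1/k$. In the product defining the box norm of $F$ for $\cD$, delete the factor $F(\gamma)$, and let $G$ be the conditional expectation of the rest given $\gamma$. By (a) and Gowers--Cauchy--Schwarz, $G$ is orthogonal to every function orthogonal to $Z(\cD)$. So $G\in Z(\cD)$.

The box configuration is itself a product space. Give it the directions formed by the lines of $\cD'$ at unmarked coordinates. Applying (b) to each vertex of the box gives $G\in Z(\cD')$. Hence $\E[FG]=0$, which says that the box norm of $F$ vanishes.

(d) We may assume $F$ is bounded. By (B3) and (B2), the mean squared distance of $F_z$ from $L^2(\cC_\delta)$ tends to zero. Now use (a).

(e) Split the first block as $u_1=(u',u'')$. Let $\cC'$ and $\cC''$ be the cylinder algebras in which that block is replaced by $u'$ and $u''$ respectively. If $G$ ignores $u'$, then (B1), with $u'$ as the parameter, gives $\E[G|\cC'']\in\cC$. Functions that ignore one of $u_2,\dots,u_k$ lie in all three algebras. So $\E[\,\cdot\,|\cC'']$ maps $L^2(\cC')$ into $L^2(\cC)$. Consequently the distance of $F$ from $L^2(\cC)$ is at most the sum of its distances from $L^2(\cC')$ and $L^2(\cC'')$.

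Iterating, it suffices to bound the distance when every block is cut down to one part of the partition. By (B3), this is at most the distance when all blocks are cut down to a union of $k$ parts. That distance tends to zero by (B2) and dominated convergence.
\end{proof}

For $\mu$-cubes and $\nu_n$-cubes, let $\Gamma$ be the space of random choices made by one coordinate. Consider the coordinates that choose variable $l$ and a uniform map $\sigma$. For a symbol $a$, let $D^{l,a}$ be the direction whose lines vary $\sigma(a)$ and fix the other values of $\sigma$. Evaluation at a vertex $y$ maps these lines onto $\Sigma$ if $y_l=a$, and to points otherwise. There is also a \emph{constant line}, on which $\sigma$ runs over the constant maps. Every vertex maps it onto $\Sigma$. By Lemma~\ref{lem:calc}(b), $V_{k-1}(C)\subseteq Z(\cD)$ for every $k$-tuple $\cD$ of these directions.

\begin{proof}[Proof of Lemma~\ref{lem:vertex}]
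For (a), let $\cD$ consist of $s+1$ copies of the constant line. If $F\perp Z_s$, then $F(C(y))$ is orthogonal to $Z(\cD)\supseteq V_s(C)$. For (b), let $\cD=(D^{l,y_l})_{l\in[n]}$. Every function of a vertex other than $y$ lies in $Z(\cD)$, while $F(C(y))\perp Z(\cD)$ if $F\perp Z_{n-1}$. So in $\E\prod_yF_y(C(y))$ we may replace each $F_y$ in turn by $\E[F_y|Z_\infty]$. Multiplying the $F_y$ by arbitrary bounded $Z_\infty$-measurable functions gives the conditional statement.
\end{proof}

\section{Polynomials with Values in a Compact Group}\label{sec:poly}

Let $Y$ be $\Sigma^n$ or $\{0,1\}^L$, and let $A$ be an abelian group. Write $\Poly_k(Y;A)$ for the group of sums of functions $Y\to A$ that each depend on at most $k$ variables. These are exactly the functions whose axis-parallel differences of order $k+1$ vanish. Their values on a Hamming ball of radius $k$ can be chosen freely and determine them. In particular, polynomials lift through quotients of $A$. An exact cube $c$ has a left inverse that is a projection, so $P\mapsto P\circ c$ maps $\Poly_k(\Sigma^n;A)$ onto $\Poly_k(\{0,1\}^L;A)$.

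A cube $\{0,1\}^m\to\Sigma^n$ \emph{with counts} $(a_l)$ is uniform subject to having $a_l$ coordinates active in variable $l$. In a cube \emph{with weights} $(t_l)$, each coordinate is independently active in variable $l$ with probability $t_l$, and the symbols are uniform subject to this.

\begin{lemma}\label{lem:compare}
Let $t_l>0$, $\sum t_l\le1$ and $a_l/n\to t_l$. Let $X$ be a compact metric space and $G$ a continuous function on $X^{\{0,1\}^m}$. The means of $G(g\circ c)$ for cubes with counts $(a_l)$ and for cubes with weights $(t_l)$ differ by $o(1)$, uniformly in $g:\Sigma^n\to X$.
\end{lemma}

\begin{proof}
By Stone--Weierstrass, assume that $G$ is a product over the vertices. It suffices to compare two count vectors with the same limit, changing one count at a time. Condition on the coordinates active in the other variables and on their symbols. Let $T$ be the set of remaining coordinates. The mean is then a matrix coefficient of the operator that changes the symbols on a random $a_l$-subset $I$ of $T$.

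The eigenvalue of this operator on degree $d$ is $\E(-1/(q-1))^{|I\cap S|}$, where $|S|=d$. For fixed $d$, its limit depends only on $\lim a_l/|T|>0$. Since $q\ge3$, its modulus is at most $\E\,2^{-|I\cap S|}$, which is uniformly small for large $d$. So the two operators differ by $o(1)$ in norm.
\end{proof}

The proof of the next lemma adapts the inductive analysis of \cite{BKSSZ10,BSS20,ASS23} from exact to approximate equality.

\begin{lemma}\label{lem:ldt}
Let $k<L$, and let $A$ be a compact abelian group with an invariant metric $|a-b|$. For every $\e>0$ there is $\eta>0$ such that the following holds for large $n$. If $g:\Sigma^n\to A$ satisfies $\E|\partial^{k+1}g(c)|<\eta$ for exact cubes $c$, then $\E|g-P|<\e$ for some $P\in\Poly_k(\Sigma^n;A)$.
\end{lemma}

\begin{proof}
The group $A$ has quotients with arbitrarily small kernel that are finite products of circles and cyclic groups. So assume $A$ is $\R/\mathbb Z$ or a finite subgroup of it. Let $\Delta(g)$ be the minimum of $(\E|g-P|^2)^{1/2}$ over polynomials $P$. Let $\rej(g)=\E|\partial^{k+1}g(c)|^2$ for $\mu$-cubes in $\Sigma^n$. By Lemma~\ref{lem:compare}, we must show that $\rej(g)\to0$ and $n\to\infty$ force $\Delta(g)\to0$.

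\emph{Small distances.} There are $\delta_0,\gamma>0$ such that $\Delta(g)\le\delta_0$ implies $\rej(g)\ge\gamma\Delta(g)^2$. To prove this, subtract a nearest polynomial and write $\Delta=\Delta(g)$. Suppose $A$ is finite. The support of $g$ has measure $\Theta(\Delta^2)$, and by (T2) exactly one of the $2^{k+1}$ vertices lies in it with probability $\Omega(\Delta^2)$.

If $A$ is the circle, lift $g$ to $s:\Sigma^n\to(-1/2,1/2]$. By minimality, $s$ is orthogonal to the real polynomials of degree at most $k$. The Efron--Stein decomposition therefore gives $\E(\partial^{k+1}s)^2\ge L^{-k-1}\Delta^2$. If at most one vertex has $|s|>2^{-k-3}$, then $|\partial^{k+1}s|\le3/4$, and so $|\partial^{k+1}s|\le3|\partial^{k+1}g|$. By (T2), two such vertices occur with probability $O(\Delta^{2+2\kappa})$. Thus $L^{-k-1}\Delta^2\le9\rej(g)+O(\Delta^{2+2\kappa})$, as required.

\emph{Large distances.} A \emph{merge} substitutes $\sigma(x_i)$ for $x_j$, where $i\neq j$ and $\sigma$ is a permutation. Call $i$ its source and $j$ its target. There are $H$ and $\beta_0>0$ such that, if $\Delta(g)>\delta_0$, at most $H$ merges produce a function with $\Delta\le\beta_0$.

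Indeed, a graph with enough edges contains a star or a matching with $h$ edges. So if $H$ is large and the bound fails, there are such merges $S_1,\dots,S_h$ with distinct targets, none of which is a source. As operators on functions they commute, preserve $\Poly_k$, and increase $(\E|\cdot|^2)^{1/2}$ by a factor of at most $\sqrt q$. Put $g'=\prod_{l\le k+1}(1-S_l)g$. Expanding the product shows that $g-g'$ is within $O(\beta_0)$ of a polynomial. The operator $\prod_{l\le k+1}(1-S_l)$ annihilates $\Poly_k$, so $S_lg'$ is within $O(\beta_0)$ of zero for $l>k+1$. Since $g'=S_lg'$ on the set where the $l$-th substitution changes nothing,
\[ \E|g'|^2\le O(h\beta_0^2)+(1-1/q)^{h-k-1}. \]
Choosing $h$ large and then $\beta_0$ small gives $\Delta(g)\le\delta_0$, a contradiction.

\emph{Random merges.} Suppose $\rej(g)\to0$ but $\Delta(g)\ge\beta$, where $0<\beta\le\min(\beta_0,\delta_0)$. Apply uniformly random merges until $M$ variables remain, and call the result $g^M$. If we start from $m$ variables, the sizes of the $M$ merged classes, in random order, form a uniform composition of $m$ \cite{Kin82}. Their squares sum to at most $2m^2/M$ in expectation.

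With probability at least $1-H/M$, either $\Delta(g^M)>\delta_0$ or the process meets a function $g''$ with $\beta\le\Delta(g'')\le\delta_0$. In the first case $\rej(g^M)$ is bounded below in terms of $M$, by compactness. In the second, condition on the first such $g''$, and let $m\ge M$ be its number of variables. A $\mu$-cube for $g^M$ is a cube for $g''$ with random counts, each of mean $pm$ and variance $O(m^2/M)$. For large $M$, Lemma~\ref{lem:compare} gives $\E[\rej(g^M)|g'']\ge\gamma\beta^2/2$. So for a fixed large $M$, the mean of $\rej(g^M)$ stays bounded away from zero as $n\to\infty$.

On the other hand, in the ultraproduct $\partial^{k+1}g=0$ almost everywhere for the weights $(p,\dots,p)$. Condition on the coordinates active in all variables but one, and on their symbols. The $k$-th difference of $g$, as a function of the remaining coordinates, takes equal values at the two ends of a noise step with a spectral gap. So it is constant almost everywhere, and the weight of this variable can be changed freely. Changing the weights one at a time gives $\partial^{k+1}g=0$ for all positive weights. As $n\to\infty$, the relative class sizes converge in law to a uniform point of the simplex. A variable with no active coordinate makes the difference vanish. Lemma~\ref{lem:compare} now gives $\E\rej(g^M)\to0$, a contradiction.
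\end{proof}

\section{Characters}\label{sec:char}

Fix $k\ge1$. A law on $\Sigma^2$ is \emph{symmetric} if it is invariant under simultaneous permutations of the symbols and gives positive mass to the diagonal. For such a law, let $W$ be the factor of $(\Sigma^2)^N$ defined by $k$ copies of the diagonal line. Unless another law is specified, we use the uniform one, so that the two points are independent.

Write $(f\otimes\bar g)(x,x')=f(x)\overline{g(x')}$. The closed span of these kernels is the space of Hilbert--Schmidt operators on $L^2(\Omega)$. It is $L^2(V)$, where $V$ is the product $\sigma$-algebra, which is smaller than the Loeb $\sigma$-algebra of pairs. Put $\cW=L^2(W)\cap L^2(V)$.

\subsection{Rank-one modules}

\begin{lemma}\label{lem:algebra}
The space $\cW$ is closed under products and adjoints of operators. On $L^2(V)$, the map $\Phi=\E[\,\cdot\,|W]$ is the orthogonal projection onto $\cW$. Every minimal projection in $\cW$ has rank one.
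\end{lemma}

\begin{proof}
Let $\kappa_1,\kappa_2\in L^2(W)$. On triples $(x,y,x')$, use $k$ copies of the line $\{(a,a,a)\}$. Lemma~\ref{lem:calc}(b) shows that $\int\kappa_1(x,y)\kappa_2(y,x')\,dy$ lies in $W$. By Fubini it also lies in $V$, and it is the kernel of the product of the two operators. This gives the first assertion.

Let $T$ be the operator of $\kappa\in L^2(W)$. Its Hilbert--Schmidt kernel is $\E[\kappa|V]$. By the spectral theorem, $T$ is a Hilbert--Schmidt limit of linear combinations of $T(T^*T)^r$, $r\ge1$. So $\E[\kappa|V]\in\cW$. Hence the projections onto $V$ and $W$ commute, which gives the second assertion.

For the third, define $O_{f,f'}g=\Phi(g\otimes\bar f')f$. This operator has norm at most $\|f\|_2\|f'\|_2$. We claim that all these operators commute, and it suffices to check this for bounded functions. On independent triples $(x,y,y')$, let $\Pi_1$ be the projection for $k$ copies of the direction with lines $\{(a,a,b):a\in\Sigma\}$. Define $\Pi_2$ in the same way from the lines $\{(a,b,a):a\in\Sigma\}$. Multiplication by a function of $y'$ commutes with $\Pi_1$, and multiplication by a function of $y$ commutes with $\Pi_2$. By Lemma~\ref{lem:calc}(b),
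\[ O_{f_1,f_1'}O_{f_2,f_2'}\,g(x)=\iint f_1(y)f_2(y')\,\Pi_1\Pi_2\big[g(x)\overline{f_1'(y)}\,\overline{f_2'(y')}\big]\,dy\,dy'. \]
The claim follows from Lemma~\ref{lem:calc}(c).

Now let $P\in\cW$ be a minimal projection, of rank $d$. Then $P\cW P=\mathbb CP$. For $g,f,f'$ in the range of $P$, this gives $\Phi(g\otimes\bar f')=\langle g,f'\rangle P/d$, and so $O_{f,f'}g=\langle g,f'\rangle f/d$. These operators commute only if $d=1$.
\end{proof}

Call $g\ne0$ \emph{atomic} if $g\otimes\bar g\in\cW$. Its \emph{module} is the closed subspace $H_g=\{h:h\otimes\bar g\in\cW\}$, which is stable under multiplication by $L^\infty(Z_{k-1})$. Since $\cW$ is a $*$-algebra, every nonzero $h\in H_g$ is atomic with $H_h=H_g$, and any two modules are equal or orthogonal. Moreover,
\begin{equation}\label{eq:anylaw}
h,h'\in H_g\quad\Longrightarrow\quad h\otimes\bar h'\in W\ \text{ for every symmetric law.}
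\end{equation}
To see this, adjoin an independent point $y$, use the line $\{(a,a,a)\}$, and average $h(x)\overline{g(y)}\cdot g(y)\overline{h'(x')}$ over $y$. Taking $x=x'$ gives $h\bar h'\in Z_{k-1}$. In particular $|h|\in Z_{k-1}$, so bounded functions are dense in $H_g$. If $|g|=1$, then $H_g=gL^2(Z_{k-1})$.

Call $f$ and $f'$ \emph{linked} if $\Phi(f\otimes\bar f')\ne0$. By Lemma~\ref{lem:algebra} and the spectral theorem, $\cW$ is the closed span of the kernels $h\otimes\bar g$ with $h\in H_g$. So $f$ and $f'$ are linked exactly when some module is orthogonal to neither.

\begin{lemma}\label{lem:detect}
If $f$ is bounded and not orthogonal to $Z_k$, then $f$ is not orthogonal to some module.
\end{lemma}

\begin{proof}
Some $(k+1)$-block box norm of $f$, say at rate $\delta$, is positive. Regard the two samples of the last block as producing a $\rho$-correlated pair, with $\rho=1-\delta$. This box norm then becomes a $k$-block box norm of $f\otimes\bar f$. So $f\otimes\bar f\not\perp W$ for $\rho$-correlated pairs. We must obtain the same conclusion for independent pairs.

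Fix $0<t<1-\rho$, and let $K$ contain each coordinate with probability $t$. Take two points that are independent on $K$ and whose parts $z,z'$ outside $K$ are $\rho'$-correlated. The whole pair is $(1-t)\rho'$-correlated. Apply Lemma~\ref{lem:calc}(b) with the diagonal line at the coordinates of $K$. Box norms are averages over slices, so $f\otimes\bar f\not\perp W$ for this pair if and only if $f_z,f_{z'}$ are linked on $\Sigma^K$ with positive probability. We know this for some $\rho'<1$, and we want it for $\rho'=0$.

For a positive-measure set of $(K,y)$, the slice $f_y$ is linked to $f_z$ for a positive measure of $\rho'$-correlated $z$. Only countably many modules are not orthogonal to $f_y$. So for one module $H$, the set $E=\{z:f_z\not\perp H\}$ has positive measure given $y$. This set is measurable, because membership is decided by box norms of $f_z\otimes\bar g$ for a bounded $0\neq g\in H$. The slices at any two points of $E$ are linked.

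Drawing $z,z'$ independently given $y$ replaces $\rho'$ by $\rho'^2$. Repeating this, we may assume $\rho'<1/4$. Put $\phi(a,b)=q\one_{a=b}-1$, and couple $z,z'$ given $y$ by
\[ \Pr[z_i,z_i'\mid y_i]=q^{-2}\big(1+\rho'\phi(y_i,z_i)+\rho'\phi(y_i,z_i')\big). \]
Each of $z,z'$ is $\rho'$-correlated with $y$, and all these probabilities are at least $q^{-2}/2$. By (T3), $E\times E$ has positive conditional measure. After averaging over $y$, the points $z,z'$ are independent.
\end{proof}

\subsection{Characters on cubes}

From now on $k<L$.

\begin{lemma}\label{lem:charatomic}
A character $\chi$ of degree $k$ lies in $Z_k$ and is atomic. In particular, either $\chi\in Z_{k-1}$ or $\chi\perp Z_{k-1}$.
\end{lemma}

\begin{proof}
Let $c$ be a $\mu$-cube and $\cD=(D^{1,0},\dots,D^{k+1,0})$. The function $\partial^{k+1}\chi(c)$ lies in $Z(\cD)$, and so do all its factors except possibly $\chi(c(0))$. Hence $\chi(c(0))\in Z(\cD)$ too, and $\chi\in Z_k$ by Lemma~\ref{lem:calc}(b).

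With only the first $k$ directions, the same argument applies to the product of the factors at $0$ and at the $(k+1)$-th unit vector. It shows that $\chi\otimes\bar\chi\in W$ for $(1-1/L)$-correlated pairs. Multiply this function along the edges of a shortest path from $0$ to $(1,\dots,1)$, now using $k$ copies of the constant line. The product telescopes, and the endpoints of the path are independent. So $\chi\otimes\bar\chi\in\cW$. For the last assertion, compare the modules $H_\chi$ and $H_1=L^2(Z_{k-1})$.
\end{proof}

The characters of degree $k$ form a group. Its $Z_{k-1}$-measurable members form a divisible subgroup, which therefore has a complement. Let $\Lambda$ be a countable subgroup of such a complement. Let $A$ be the compact dual of $\Lambda$, written additively, and let $\xi:\Omega\to A$ be the evaluation map.

\begin{lemma}\label{lem:gauge}
Let $C:Y\to\Omega$ be a $\mu$-cube or a $\nu_n$-cube with $n\ge k$. Given $V_{k-1}(C)$, the law of $\xi\circ C$ is invariant under translation by $\Poly_k(Y;A)$. For a $\mu$-cube, it is Haar measure on a coset of $\Poly_k(Y;A)$.
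\end{lemma}

\begin{proof}
Suppose $(\chi_y)\in\Lambda^Y$ does not annihilate $\Poly_k(Y;A)$. Then there are a set $S$ of $k$ variables and an assignment $a$ to them such that $\chi^*=\prod_{y_S=a}\chi_y\ne1$. Let $\cD=(D^{l,a_l})_{l\in S}$, and fix $y^0$ with $y^0_S=a$.

If $y_S\ne a$, then $\chi_y(C(y))\in Z(\cD)$. If $y_S=a$, then $\chi_y(C(y))\overline{\chi_y(C(y^0))}\in Z(\cD)$ by \eqref{eq:anylaw}. So $\prod_y\chi_y(C(y))$ is $\chi^*(C(y^0))$ times a function in $Z(\cD)$. As $\chi^*\perp Z_{k-1}$, the product is orthogonal to $Z(\cD)\supseteq V_{k-1}(C)$. Thus all the relevant conditional Fourier coefficients vanish, which proves invariance. On a $\mu$-cube, the differences of $\xi$ over all $(k+1)$-dimensional faces lie in $V_{k-1}(C)$, and they determine the coset.
\end{proof}

\section{Realization}\label{sec:real}

We start with two observations about Definition~\ref{def:real}.

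First, if its conclusion holds for a map $\Theta'$, then it holds for every Borel function $h\circ\Theta'$. Only (R1) needs an argument. Embed the range of $h$ in the Hilbert cube and approximate $h$ in probability by a continuous $h'$. The error $d(h,h')$ is controlled at the points $C(y)$ by (R2), since $c(0)$ is uniform. It is controlled on $\Sigma^{n_j}$ by the definition of a lifting.

Second, we may require the following along with (R1)--(R3). Let $\xi$ be \emph{any} measurable map into a compact metric space, with lifting $(\xi_j)$. For finitely many bounded Borel functions $H$ and continuous functions $G$,
\begin{equation}\label{eq:transfer}
\big|\E\,H(\Theta\circ C\circ c)\,G(\xi_j\circ c)-\E_{c'\sim\mu}H(\Theta\circ c')\,G(\xi\circ c')\big|<\e.
\end{equation}
Indeed, approximate $H$ in $L^1$ by a continuous $H'$ and apply (R2) to $|H-H'|$. Use (R1) to replace $\Theta\circ C$ by $\Theta_j$, and finish with Lemma~\ref{lem:compare}.

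\subsection{The base}

The decomposition in the next proof is a limiting form of the regularization of polynomials in \cite{Kan17,DS14,HMP24}.

\begin{proposition}\label{prop:base}
$Z_0$ is realizable.
\end{proposition}

\begin{proof}
Let $\cH_d\subseteq L^2(\Omega)$ consist of the limits of real functions of pure Efron--Stein degree $d$ and bounded norm. By (T2) and saturation it is a closed subspace, and its members have finite fourth moments. With a single mark, the squared distance of a bounded $F$ from $L^2(\cC_\delta)$ is the limit of $\sum_S(1-(1-\delta)^{|S|})\|F_j^{=S}\|_2^2$. It follows that the real part of $L^2(Z_0)$ is $\bigoplus_d\cH_d$.

Call $Q\in\cH_1$ \emph{regular} if it is orthogonal to all functions of one coordinate. For $d\ge2$, call $Q\in\cH_d$ regular if it is orthogonal to all products $Q'Q''$ with $Q'\in\cH_b$, $Q''\in\cH_{d-b}$ and $0<b<d$. The degree-$d$ part of $Q'Q''$ differs from $Q'Q''$ by a polynomial of lower degree. By induction on $d$, any countable set of $Z_0$-measurable functions is therefore measurable with respect to countably many coordinates $x_i$ and an orthonormal family of regular polynomials $Q_b\in\cH_{d_b}$. We may assume that $\Theta$ lists these, with each $Q_b$ valued in $[-\infty,\infty]$.

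A regular polynomial satisfies the hypothesis of (T5). Otherwise its tensor correlates with a product of two unit tensors. These may be taken symmetric and zero on repeated coordinates, and then they define $Q',Q''$ with $\E[QQ'Q'']\ne0$. Passing from $Q$ to $Q(C(y))$ applies an isometry to each index of the tensor, so (T5) also applies on a $\nu_n$-cube $C$. Thus the vectors $Q_b\circ C$ are independent Gaussian vectors, and they are independent of the types of the listed coordinates. The covariance of $Q_b\circ C$ is $\rho(y,y')^{d_b}$, where
\[ \rho(y,y')=\frac\alpha q+\Big(1-\frac\alpha q\Big)\frac1n\sum_{m=1}^n\frac{q\one_{y_m=y'_m}-1}{q-1}. \]
The Fourier coefficients of $\rho^{d}$ are positive on all levels up to $d$ and vanish above. So $Q_b\circ C$ is a nondegenerate Gaussian vector in $\Poly_{d_b}(\Sigma^n;\R)$.

Choose finitely many components of $\Theta$ such that the others contribute less than $\e/2$ to the metric. We change the law of these components only. For a chosen coordinate $i=(i_j)$, require $C(y)_i=y_{i_j}$, an event of positive probability. For a chosen polynomial with lifting $(Q_{b,j})$, give $Q_b\circ C$ the law of
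\[ \sqrt{1-\eta}\,Q_{b,j}+\sqrt\eta\,G_b, \]
where the $G_b$ are independent and have the original Gaussian laws. By nondegeneracy this defines a density $w_j$. For small $\eta$ it satisfies (R1).

By Lemma~\ref{lem:compare}, the joint law of the chosen components of $\Theta_j\circ c$ converges weakly to their law on a $\mu$-cube. For every $c$, the vector $G_b\circ c$ has the law of $Q_b$ on a $\mu$-cube, which is nondegenerate on $\Poly_{d_b}(\{0,1\}^L;\R)$. Convolution with it turns weak convergence into convergence in total variation, and the limit law is unchanged. The other components have their original law, independently of $c$ and of the chosen components. This proves (R2). The vectors $Q_{b,j}\circ c$ have bounded second moments, so the same convolution gives (R3).
\end{proof}

\subsection{Adding characters}

Let $\cY_k$ be generated by $Z_{k-1}$ and the characters of degree $k$. By Lemma~\ref{lem:charatomic}, $\cY_k\subseteq Z_k$.

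\begin{proposition}\label{prop:ext}
If $Z_{k-1}$ is realizable, then so is $\cY_k$.
\end{proposition}

\begin{proof}
We may assume $\Theta=(\Psi,\xi)$, where $\Psi$ is $Z_{k-1}$-measurable and $\xi:\Omega\to A$ is as in Lemma~\ref{lem:gauge}. Put $\bG=\Poly_k(\{0,1\}^L;A)$. Enlarging $\Psi$, we may also assume that on a $\mu$-cube $c'$ the coset $\xi\circ c'+\bG$ is a Borel function $\bG_b$ of $b=\Psi\circ c'$. Given $b$, the vector $\xi\circ c'$ is uniform on $\bG_b$. Write $n=n_j$.

\emph{A small random polynomial.} Choose a quotient of $A$ with small kernel that is a product of a torus and a finite group. For each circle factor, take an independent copy of
\[ \eta\binom nk^{-1/2}\sum_{|S|=k}g_{S,y_S}\pmod 1, \]
where the $g_{S,y_S}$ are independent standard Gaussians. Take zero in the finite factor. Let $P^\circ$ be a uniform lift of this polynomial to $\Poly_k(\Sigma^n;A)$. Its law is absolutely continuous with respect to Haar measure. With $\eta$ and the kernel small enough, $\E|P^\circ(y)|$ is as small as we wish, uniformly in $n$.

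Restrict the real Gaussian sum to an exact cube $c$. Its covariance does not depend on $c$, and it converges to $\eta^2(1-p|\omega-\omega'|)^k$, with $|\cdot|$ the Hamming weight. This limit is nondegenerate on $\Poly_k(\{0,1\}^L;\R)$. Hence $P^\circ\circ c$ has a continuous density $r_n$ on $\bG$, independent of $c$, and $r_n$ converges uniformly to a density $r$.

Let $F$ be one of the test functions. Approximate $r$ uniformly by a trigonometric polynomial. On $\zeta\in\bG_b$, the function $\int F(b,\zeta+P)r(P)\,dP$ is then uniformly approximated, as closely as we wish, by a finite sum
\[ \tilde F(b,\zeta)=\sum_\lambda H_\lambda(b)\lambda(\zeta). \]
Here the $\lambda$ are continuous homomorphisms from $A^{\{0,1\}^L}$ to the unit circle, and the $H_\lambda$ are bounded and Borel. Since $\xi\circ c'$ is uniform on $\bG_b$, the functions $F$ and $\tilde F$ have nearly the same mean on $\mu$-cubes.

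\emph{The new density.} Realize $\Psi$ with an error parameter chosen after all the data above, and draw $C$ from the resulting density. Almost surely, $\partial^{k+1}\xi(C\circ c)$ is a fixed Borel function of $\Psi\circ C\circ c$. Applying \eqref{eq:transfer} to finitely many elements of $\Lambda$, we can make
\[ \E|\partial^{k+1}(\xi_j-\xi\circ C)(c)| \]
as small as we wish. By Lemma~\ref{lem:ldt} and Markov's inequality, there is a polynomial $P_C\in\Poly_k(\Sigma^n;A)$ for which $\E|\xi\circ C+P_C-\xi_j|$ is as small as we wish. It can be chosen measurably from a countable dense set.

Put $\xi'=\xi\circ C+P_C+P^\circ$. By Lemma~\ref{lem:gauge} and the absolute continuity of $P^\circ$, the law of $(\Psi\circ C,\xi')$ is absolutely continuous with respect to the law of $(\Psi\circ C,\xi\circ C)$ under $\nu_n$. Let $w_j$ be its density. Then (R1) holds by construction.

For (R2), put $b=\Psi\circ C\circ c$. Averaging first over $P^\circ$, and then using the uniform continuity of $\tilde F$ in $\zeta$, we get
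\[ \E F(b,\xi'\circ c)\approx\E\tilde F\big(b,(\xi\circ C+P_C)\circ c\big)\approx\E\tilde F(b,\xi_j\circ c). \]
By \eqref{eq:transfer}, the last expression is close to the mean of $\tilde F$ on $\mu$-cubes, and hence to that of $F$. Finally, given $b$, the vector $\xi'\circ c$ has density at most $\sup r_n$ on $\bG_b$. So (R3) for $\Psi$ implies (R3) for $\Theta$.
\end{proof}

\section{The Inverse Theorem}\label{sec:inverse}

We prove Theorem~\ref{thm:structure} by induction on $k$, for all ultraproducts simultaneously. The case $k=0$ is Proposition~\ref{prop:base}. Assume the theorem below $k$. By Proposition~\ref{prop:ext}, $\cY_k$ is realizable in every ultraproduct, and it remains to show that $Z_k=\cY_k$.

If this fails, there is a bounded nonzero $f\in Z_k$ orthogonal to $\cY_k$. By Lemma~\ref{lem:detect}, $\langle f,g\rangle\ne0$ for some atomic $g$ with $|g|\le1$. In particular $g\not\perp Z_k$. We show that $H_g$ contains a character $\chi$. Then $g\in\chi L^2(Z_{k-1})\subseteq L^2(\cY_k)$, which is a contradiction.

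Let $K\subseteq N$ be internal. By Lemma~\ref{lem:calc}(d), applied to $g\otimes\bar g$, almost all slices $g_z$ lie in a single module $H^K$ of $\Sigma^K$. Call $K$ \emph{good} if $H^K$ contains a character of degree $k$ on $\Sigma^K$. Finite sets are good, since all functions on them lie in $Z_0$. Our goal is to show that $N$ is good.

\subsection{Operations on good sets}

\begin{lemma}\label{lem:good}
Internal subsets of good sets are good. Adding finitely many coordinates to a good set gives a good set. If $N$ has a finite internal partition into at least $k$ parts such that all unions of $k$ parts are good, then $N$ is good.
\end{lemma}

\begin{proof}
Let $\chi\in H^K$ be a character and let $K'\subseteq K$. Almost every slice of $g$ on $K$ is $\chi$ times a function in $Z_{k-1}$. So almost all slices of $\chi$ on $K'$ lie in $H^{K'}$, and the ratio of two of them lies in $Z_{k-1}$. In the relation $\partial^{k+1}\chi(c)\in V_{k-1}(c)$, freeze a typical value of the part of $c$ outside $K'$. Use Lemma~\ref{lem:calc}(d), and replace the $2^{k+1}$ slices of $\chi$ that occur by a single one. This shows that a typical slice is a character on $\Sigma^{K'}$.

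If finitely many coordinates are added to $K$, let $\chi$ ignore them. It stays in the required module, because single coordinates are $Z_0$-measurable.

For the last assertion, let $I_1,\dots,I_m$ be the parts, and put $I_S=\bigcup_{l\in S}I_l$. For $|S|\le k$, choose a character $\chi_S\in H^{I_S}$ and regard it as a character on $\Omega$. Solve the triangular system
\[ \sum_{S\supseteq U,\ |S|\le k}c_S=1\qquad(|U|\le k) \]
in integers, and put $\chi=\prod_S\chi_S^{c_S}$. Fix $T$ with $|T|=k$. By M\"obius inversion, $\sum_{S\cap T=U}c_S=\one_{U=T}$ for $U\subseteq T$. A typical slice of $\chi_S$ on $I_T$ is $\chi_{S\cap T}$ times a function in $Z_{k-1}$. So a typical slice of $\chi$ on $I_T$ is $\chi_T$ times such a function, and the slices of $g\bar\chi$ on $I_T$ lie in $Z_{k-1}$. Lemma~\ref{lem:calc}(e) gives $g\bar\chi\in Z_{k-1}$. Hence $H_g=H_\chi$.
\end{proof}

\subsection{Small sets are often good}

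A \emph{$\delta$-random} set contains each coordinate independently with probability $\delta$.

\begin{lemma}\label{lem:local}
For some $\delta\in(0,1)$, there is an internal family of good sets that contains a $\delta$-random set with positive probability.
\end{lemma}

\begin{proof}
Suppose not. We construct a character in a second ultraproduct, made of smaller and smaller bad sets. We then use realization to transfer it back to one of these sets.

\emph{Choosing bad sets.} Since $g\not\perp Z_k$, some $(k+1)$-block box norm of $g$ at a small rate is positive. So $\E\,\partial^{k+1}g=\beta>0$ on a random cube with domain $\{0,1\}^{k+1}$ whose type law $\tau$ has full support. Let $\tau_\mu$ be the type law of a $(k+1)$-dimensional face of a $\mu$-cube, and choose $t>0$ with $\tau\ge t\tau_\mu$. For $\delta<t$, write $\tau=\delta\tau_\mu+(1-\delta)\tau_\delta$.

The cube can be sampled by taking a $\delta$-random $K$, a cube $c$ on $K$ with types $\tau_\mu$, and a cube $y$ outside $K$ with types $\tau_\delta$. All vertices of $y$ are uniform. By (T1),
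\[ \E_K\E_c\big|\E_y\partial^{k+1}g(c,y)-\beta\big|^2\le\delta/t. \]
Take $\delta=1/i$ for large $i$. By Markov's inequality and our assumption, there is a set $K_i$ that is not good and for which the mean over $c$ is at most $2/(it)$. This set is infinite. Write $K_i=(K_{ij})_j$.

\emph{A character in the limit.} Form the ultraproduct over pairs $(i,j)$, where a set of pairs is large if, for most $i$, it contains $(i,j)$ for most $j$. The lifting $(g_j)$ defines a function $g^*$ there. It is atomic, because the approximations of $g\otimes\bar g$ by finite sums of products of bounded internal cylinder functions remain valid. Put $K^*=(K_{ij})$ and $\Omega^*=\Sigma^{K^*}$. Almost all slices $g^*_z$ lie in one module $H^*$ of $\Omega^*$, and
\begin{equation}\label{eq:constant}
\E_y\partial^{k+1}g^*(c,y)=\beta\qquad\text{for almost every }c.
\end{equation}

Supports of members of $H^*$ are $Z_{k-1}$-measurable, so one member has a support containing all the others up to null sets. By \eqref{eq:constant} this support is all of $\Omega^*$. Dividing by the modulus gives $\chi^*\in H^*$ with $|\chi^*|=1$. Write $g^*_z=\chi^*m_z$, with $m_z\in Z_{k-1}$. Then \eqref{eq:constant} says that $\beta$ is $\partial^{k+1}\chi^*(c)$ times an average over $y$ of $V_{k-1}(c)$-measurable functions. By Fubini, this average lies in $V_{k-1}(c)$. So $\chi^*$ is a character on $\Omega^*$.

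Choose $z=(z_i)$ such that $\varphi=g^*_z=\chi^*m_z$ is nonzero and $g_{z_i}\in H^{K_i}$ for most $i$. This is possible because the exceptional $z_i$ can be covered by an internal set of measure less than $1/i$.

\emph{Transferring the character.} By the induction hypothesis, there is a countable family of real polynomials of finite norm and of characters of degrees at most $k$ on $\Omega^*$, containing $\chi^*$, such that almost everywhere:
\begin{enumerate}[label=(\roman*),nosep]
\item each polynomial is finite;
\item for each character $\chi$ of degree $l$ in the family, $\partial^{l+1}\chi(c)$ is a Borel function of the values on $c$ of the polynomials and of the characters of degree less than $l$;
\item $\varphi\overline{\chi^*}$ is a Borel function of the polynomials and of the characters of degree less than $k$.
\end{enumerate}
Let $\Theta$ list $\varphi$ and this family. Conditions (i)--(iii) say that $\Theta\circ c$ avoids a Borel set $\mathcal N$, which is null for $\mu$-cubes.

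Realize the $\cY_k$-measurable map $\Theta$ with an error $\e$ much smaller than $\|\varphi\|_2^2$. Fix $i$ such that the densities exist for most $j$, the slice $g_{z_i}$ lies in $H^{K_i}$, and $\|g_{z_i}\|_2\ge\|\varphi\|_2/2$. By (R3), there are open sets $O_r\supseteq\mathcal N$, $r\ge1$, with $\Pr[\Theta\circ C\circ c\in O_r]<4^{-r}$ for all these $j$. By Markov's inequality we can choose cubes $C_j:\Sigma^{K_{ij}}\to\Omega^*$ such that
\[ \Pr_c[\Theta\circ C_j\circ c\in O_r]\le4\cdot2^{-r}\quad\text{for all }r, \]
the error in (R1) is at most $4\e$, and every polynomial in the family restricts to a real polynomial of no larger degree. The last condition holds almost surely.

Let $\Theta'$ be the limit over $j$ of $\Theta\circ C_j$. It is a map on $\Sigma^{K_i}$. By Lemma~\ref{lem:compare}, its law on a $\mu$-cube is the weak limit of the laws of $\Theta\circ C_j\circ c$. As $O_r$ is open, this law gives it mass at most $4\cdot2^{-r}$. So $\mathcal N$ is null, and (i)--(iii) hold for $\Theta'$.

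The polynomial components of $\Theta'$ are finite almost everywhere. By (T2) and the Paley--Zygmund inequality they have bounded norm, so they lie in $Z_0$. By (ii), Lemma~\ref{lem:charatomic} and induction on $l$, the components coming from characters of degree $l$ are characters of degree $l$, and they lie in $Z_l$. By (iii), the component $\varphi'$ coming from $\varphi$ lies in $H_{\chi'}$ for a character $\chi'$ of degree $k$. But $\varphi'$ is within $O(\e)$ of $g_{z_i}$ in $L^1$, so the two are not orthogonal. Hence $H^{K_i}=H_{\chi'}$, and $K_i$ is good. This is a contradiction.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

Let $\mathcal G$ be the downward closure of the family in Lemma~\ref{lem:local}. It is internal, and its members are good by Lemma~\ref{lem:good}. Choose an integer $m\ge2k/\delta$, and then $0<\e<1/\binom mk$.

By Russo's formula, there is a bias $\delta'\in[\delta/2,\delta]$ at which $\mathcal G$ has total influence $O(1/\delta)$. Its measure at this bias is bounded away from zero, by monotonicity. By (T4), there are a finite set $J$ and an assignment to $J$ under which $\mathcal G$ has conditional measure at least $1-\e$. Since $\mathcal G$ is closed downward,
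\[ \Pr[K\setminus J\in\mathcal G]\ge1-\e \]
for a $\delta''$-random $K$, whenever $\delta''\le\delta/2$.

Partition $N$ at random into $m$ parts. A union of $k$ parts is $(k/m)$-random. By a union bound, there is a partition for which every such union lies in $\mathcal G$ after $J$ is removed. By Lemma~\ref{lem:good}, all these unions are good, and so $N$ is good. Thus $Z_k=\cY_k$, which completes the induction. \qed

\section{Further Directions}\label{sec:further}

\begin{enumerate}
\item Our proof gives no bound on $M$. What bounds hold for properties defined by finitely many forbidden restrictions, and which of them have testers with $\mathrm{poly}(1/\e)$ queries?
\item The direct sum test of \cite{DG19} is independent of the alphabet size. Is there a version of Theorem~\ref{thm:main} that is uniform over alphabets? Such a theorem would also cover hereditary properties of partite hypergraphs. Lemma~\ref{lem:detect} and Proposition~\ref{prop:base} both use that $q$ is fixed.
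\item For $q\ge3$, we require closure under embeddings built from arbitrary maps $\Sigma\to\Sigma$. Does it suffice to allow the constants and a transitive group of permutations? This would include affine-invariant properties over every prime field.
\end{enumerate}

\end{document}
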